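\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lf}{\operatorname{in}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{Principalization and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

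\begin{abstract}
We prove versions of principalization and of resolution, with local complete
intersections in place of regular schemes. They apply to complete local rings
with infinite residue field, including mixed characteristic, and to $F$-finite
rings that contain an infinite field.
\end{abstract}

\maketitle

Duality for coherent sheaves is simplest on a local complete intersection,
where the structure sheaf itself is dualizing. Koll\'ar's notes \cite{Kol18}
show what has to be changed on other schemes. Reflexive hulls give way to
torsion free $S_2$-hulls, a dualizing sheaf has to be constructed, and the
formula of Serre and Reid for the conductor becomes an inequality. One can ask
whether all this can be avoided by blowing up. In characteristic 0 it can, by
\cite{Hir64}.

I show that both main theorems of Hironaka have analogs for the usual rings of
local algebra, in every dimension and characteristic. One has to replace
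\begin{itemize}
\item regular schemes by local complete intersections, abbreviated as lci, and
\item regular centers by regularly embedded centers.
\end{itemize}
The first result is principalization.

\begin{thm}\label{princ.thm}
Let $R$ be one of the following.
\begin{enumerate}
\item A regular, $F$-finite domain that contains an infinite field.
\item $\Lambda[[x_1,\dots,x_a]][y_1,\dots,y_b]$, where $\Lambda$ is an
infinite field or a Cohen ring with infinite residue field.
\end{enumerate}
Then for every nonzero ideal $\fa\subset R$ there is a sequence of blow-ups
$$
\pi: X_r\to X_{r-1}\to\cdots\to X_0=\spec R
$$
such that every center is regularly embedded, every center lies over $V(\fa)$,
and $\fa\OO_{X_r}$ is invertible.
\end{thm}

In particular, the $X_i$ are lci and $R\pi_*\OO_{X_r}=\OO_{X_0}$; see
\cite[Exp.VII]{SGA6}. Theorem~\ref{princ.thm} leads to lci models of singular
rings.

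\begin{thm}\label{lci.thm}
Let $S$ be an integral domain that is either
\begin{enumerate}
\item $F$-finite and contains an infinite field, or
\item of finite type over a complete local ring with infinite residue field $k$.
\end{enumerate}
Let $W\subsetneq Y:=\spec S$ be a closed subset that contains the singular
locus. In case (2), if $k$ has characteristic $p>0$ and $p\neq 0$ in $S$,
assume also that $W\supset V(p)$. Let $\fa\subset S$ be an ideal such that
$V(\fa)\subset W$.

Then there is an ideal $I\subset S$ such that $V(I)\subset W$, the blow-up
$Y':=B_IY$ is lci and $\fa\OO_{Y'}$ is invertible.
\end{thm}

On $Y'$ the naive double dual is the torsion free $S_2$-hull, and the conductor
inequality of \cite[Thm.3]{Kol18} is an equality. Every proper birational
morphism is dominated by a blow-up \cite[Tag 081T]{stacks}, so we get the
following.

\begin{cor}\label{cofinal.cor}
Let $S$ be as in Theorem~\ref{lci.thm}. Then every proper, birational model of
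$\spec S$ is dominated by a projective, birational, lci model. Every valuation
ring between $S$ and its quotient field is a filtered union of lci local rings,
essentially of finite type over $S$. \qed
\end{cor}

These results fall short of resolution. I do not claim that the models are
normal. The proofs also use that the base is affine and that there are
infinitely many constants; see (\ref{last.ques}).

\begin{say}[Earlier work]
Resolution of quasi-excellent schemes is known up to dimension 3 \cite{CP19}.
In all dimensions one has the alterations of de~Jong \cite{dJ96} and the local
uniformization of Gabber \cite{ILO14}, but these enlarge the function field.
The closest birational results that I know for the above rings are the
Cohen--Macaulay models of Faltings, Kawasaki and \v{C}esnavi\v{c}ius
\cite{Fal78, Kaw00, Ces21}. Their theorems are global and preserve more, but
give a weaker class of singularities. Normal Cohen--Macaulay models of schemes
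of finite type over an infinite field or a mixed characteristic DVR are
constructed in \cite{MacB26}. Popescu writes many valuation rings as limits of
complete intersections \cite{Pop20, Pop21}.

For varieties over perfect fields, resolution has recently been announced. The
report \cite{JS26} sketches a proof in large characteristic and mentions an
anonymous Lean proof in all positive characteristics; see also \cite{Tia26}. I
have not checked these and do not use them. The rings considered here need not
be of finite type over a field, or contain one.
\end{say}

\begin{say}[The method]
Near a generic point of $V(\fa)$ the generators of $\fa$ are, up to high order,
polynomials in local parameters. We enlarge this set of polynomials until it is
closed under division with remainder, as in elimination theory \cite{Coh69},
and then treat them in order of increasing degree. Each one is either negligible
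or a monomial times a function that is a non-zerodivisor on the boundary strata.
This gives a regularly embedded center. The argument is modeled on the key
polynomials of MacLane \cite{MacL36}; compare \cite{Tei03, NS25}. Only finitely
many polynomials are involved, so limit key polynomials do not appear.

The main difficulty is the smaller closed set where these expansions break
down. Noetherian induction gives a sequence of blow-ups there, but it is
unrelated to our parameters. We move it by a generic formal translation in the
direction of the parameters. The coordinates of the translation then serve as
new variables, to which the same division process applies. The use of such
small perturbations goes back at least to \cite{Elk73}.
\end{say}

\medskip
\noindent{\bf Assumptions.} Except for valuation rings, all rings and schemes
are noetherian. An ideal and the ideal it generates on a blow-up are denoted by
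the same letter. A relation holds {\it at $z$} if it holds in the local ring
$\OO_z$.

\section{Monomials and towers}

\begin{defn}\label{boundary.defn}
A {\it boundary} on an integral scheme $Z$ is a finite collection of effective
Cartier divisors $D_i$ such that, at every point $z$, the equations
$s_1,\dots,s_r$ of those $D_i$ that contain $z$ form a regular sequence. The
$D_i$ may be reducible and nonreduced. We replace them by their connected
components whenever convenient.

Non-units $G_1,\dots,G_k\in\OO_z$ are {\it transversal} if
$s_1,\dots,s_r,G_1,\dots,G_k$ is a regular sequence.

A fractional ideal is {\it monomial} if it has the form
$\OO_Z(-\sum a_iD_i)$ where $a_i\in\ZZ$. This can be checked at points. A
rational function is {\it sharp} at $z$ if it is a unit times
$\prod s_i^{a_i}$.

\medskip
{\it Warning on terminology.} Our monomial ideals are invertible. A sum of
monomial ideals is usually not monomial.
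\end{defn}

\begin{defn}[Towers]\label{tower.defn}
A closed subscheme $\Gamma\subsetneq Z$ is {\it permissible} if, at each of its
points, its ideal is generated by some of the $s_i$ and by a transversal
sequence $G_1,\dots,G_k$. Either part may be empty.

Let $e$ be one of these generators and $g_2,\dots,g_l$ the others. The
corresponding chart of $B_\Gamma Z$ is given by the regular sequence
$g_i-eg_i'$ in $Z\times\Aff^{l-1}$; see \cite[Tag 0BIQ]{stacks}. The
exceptional divisor $(e=0)$ is $\Gamma\times\Aff^{l-1}$, with coordinates
$g'_i$. It follows that the exceptional divisor and the strict transforms of
the $D_i$ form a boundary on $B_\Gamma Z$. If $Z$ is lci then so is
$B_\Gamma Z$.

Let $R$ be a regular domain. Fix $\varpi\in R$ such that either $\varpi=1$, or
$\varpi\neq 0$ and $R/(\varpi)$ is regular. We give $X:=\spec R$ the boundary
$(\varpi=0)$. A {\it tower over} a closed subset $W\subset X$ is a sequence of
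permissible blow-ups $Z\to\cdots\to X$ whose centers lie over $W$.
\end{defn}

The following is a case of the algorithm of Goward \cite{Gow05}, extended to
such boundaries by Harris \cite{Har13}.

\begin{lem}\label{compare.lem}
Given finitely many monomial ideals, there is a sequence of blow-ups of
intersections of 2 boundary divisors, after which these ideals are totally
ordered by inclusion at every point. In particular, their sums become monomial.
\end{lem}

Proof. It is enough to treat 2 ideals. Let $\sum a_iD_i$ be the divisor of
their quotient. To intersecting divisors $D_i,D_j$ with $a_i>0>a_j$ assign the
pair $\bigl(\max\{a_i,-a_j\},\min\{a_i,-a_j\}\bigr)$. Blow up an intersection
whose pair is lexicographically largest. This separates $D_i$ from $D_j$. The
exceptional divisor has coefficient $a_i+a_j$, so all new pairs are smaller.
Eventually no pairs are left. \qed
\medskip

We say that (\ref{compare.lem}) makes the ideals {\it comparable.} If we start
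with a tower over $W$ then we get a tower over $W$, since of 2 intersecting
boundary divisors at least one lies over $W$.

\begin{say}[Leading forms]\label{lead.say}
A {\it weighted point} is a point $z\in Z$ with positive integers
$w_1,\dots,w_r$ attached to $s_1,\dots,s_r$. Sharp functions and monomial ideals
then have a weight $w(\ )$. As in \cite{Wlo22}, we use the rings
$$
\RR_z:=\OO_z[\lambda,\sigma_i^{\pm1}]/(s_i-\lambda^{w_i}\sigma_i)
\qtq{and}
\gr_z:=\RR_z/(\lambda)=\bigl(\OO_z/(s_1,\dots,s_r)\bigr)[\sigma_i^{\pm1}].
$$
Since $\lambda$ and the relations form a regular sequence, $\lambda$ is a
non-zerodivisor on $\RR_z$. Thus $\RR_z$ is a subring of $k(Z)(\lambda)$. A
non-unit of $\OO_z$ is transversal iff it is a non-zerodivisor on $\gr_z$.

If $f$ lies in a monomial ideal $\nu$, let $\lf_\nu(f)\in\gr_z$ be the class of
$f/\lambda^{w(\nu)}$. It is 0 if $f$ lies in a monomial ideal that is strictly
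smaller at $z$. If $f$ is sharp then its {\it leading form}
$\lf(f):=\lf_{(f)}(f)$ is a unit.

Let $\Gamma$ be as in (\ref{tower.defn}) and $z'\in B_\Gamma Z$ a weighted point
over $z\in\Gamma$, lying in the chart of $e$. The $s_i$ are sharp at $z'$, and
we always give $z$ the induced weights.

\medskip
{\it Claim \ref{lead.say}.1.} $\RR_{z'}$ is a localization of
$\RR_z\bigl[G_j/\lambda^{w(e)}: 1\leq j\leq k\bigr]$.
\medskip

Proof. The second ring is contained in the first. Invert those of its elements
that are units in $\RR_{z'}$. The resulting ring contains
$(e/\lambda^{w(e)})^{\pm1}$ and all the $g_i/\lambda^{w(e)}$. So it contains the
$g_i'$ and $\OO_{z'}$. Each new $\sigma$ is an old one, or $e/\lambda^{w(e)}$,
or a quotient of these. \qed
\medskip

In particular, the blow-ups of (\ref{compare.lem}) only localize $\gr_z$.
\end{say}

\begin{lem}\label{transv.lem}
Let $0\neq\fc\subset\OO_Z$ be an ideal and let $M\subset\fc$ be monomial or $0$.
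Assume that at every $z\in V(\fc)$ we have $\fc=(G_1,\dots,G_k)+M$, where the
$G_j$ are transversal.

Then $\fc$ becomes monomial after a sequence of permissible blow-ups with centers
over $V(\fc)$. If $z'$ is a weighted point over $z\in V(\fc)$ then $\gr_{z'}$ is
a localization of the polynomial ring
$$
\bigl(\gr_z/(G_1,\dots,G_k)\bigr)[T_1,\dots,T_k]
\qtq{where} T_j=\lf_{\fc}(G_j).
$$
\end{lem}

Proof. If $M=0$, blow up $\fc$. Otherwise pick a $D_i$ that appears in $M$ and
meets $V(\fc)$. Blow up $\fc+\OO_Z(-D_i)$, which is locally
$(G_1,\dots,G_k,s_i)$. Let $e$ be the equation of the exceptional divisor. Then
$\fc/e$ and $M/e$ satisfy the assumptions, with $G_j/e$ in place of $G_j$, and
$V(\fc/e)$ is disjoint from the strict transform of $D_i$. So the sum of the
coefficients of $M$ along the divisors that meet $V(\fc)$ goes down, and the
process stops.

Repeated use of (\ref{lead.say}.1) shows that $\RR_{z'}$ is a localization of
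$\RR_z[G_j/\lambda^{w(\fc)}]$. Since $\lambda,G_1,\dots,G_k$ is a regular
sequence, this ring is $\RR_z[T_j]/(\lambda^{w(\fc)}T_j-G_j)$. Now set
$\lambda=0$. \qed

\begin{lem}\label{fiber.lem}
Assume that $R$ has an infinite subset $\Theta$ whose pairwise differences are
units. Let $Z\to X\times\Aff^n$ be a tower over $W\times\Aff^n$. Then there is a
$\theta\in\Theta^n$ such that its restriction to $X\times\{\theta\}$ is a tower
over $W$, whose centers and boundaries are the restrictions of those of $Z$.
\end{lem}

Proof. We cut by one coordinate $t$ at a time. At each stage of the tower take
all intersections of boundary divisors, and their intersections with the center.
Each of their finitely many associated points lies on at most one of the
hypersurfaces $(t=\theta)$. For any other $\theta$, the sequences
$s_1,\dots,s_r$ and $s_1,\dots,s_r,G_1,\dots,G_k$ stay regular when we append
$t-\theta$. Regular sequences in a local ring can be permuted, so the boundaries
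and the centers restrict as claimed. The equations in (\ref{tower.defn}) show
that the blow-ups commute with the restriction. \qed

\begin{say}[Twisting a tower]\label{twist.say}
Let $\fd\subset R$ be an ideal, $A:=R[t_1,\dots,t_n]$ and $\hat A$ its
$\fd$-adic completion. Let $\Psi:R\to\hat A$ be a homomorphism that fixes
$\varpi$ and is the identity modulo $\fd^2$. Setting $\Psi(t_j):=t_j$ extends it
to an automorphism of $\hat A$, since it induces the identity on the associated
graded ring.

Let $Z\to X$ be a tower over $W\subset V(\fd)$. Its pull-back by the flat map
$\Psi:R\to\hat A$ is a sequence of permissible blow-ups whose centers are killed
by a power of $\fd$. The map $A\to\hat A$ is flat, and an isomorphism modulo
every $\fd^k$. So the centers descend, one at a time, and we get a tower
$$
Z^\Psi\to X\times\Aff^n \qtq{over} W\times\Aff^n.
$$
A point $z\in Z^\Psi$ over $V(\fd)$ has an image $y\in Z$. By construction, the
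following hold.
\begin{enumerate}
\item For every $k$, the ring $\OO_z/\fd^k$ is a localization of
$(\OO_y/\fd^k)[t_1,\dots,t_n]$. The boundaries correspond, and $f\in R$, viewed
in $\OO_y$, maps to $\Psi(f)$.
\item If $I\subset R$ contains a power of $\fd$ and is monomial on $Z$, then
$\Psi(I)$ defines an ideal of $A$ that is monomial on $Z^\Psi$.
\item If $\fd$ is monomial at $z$ then $\gr_z$ is a localization of
$\gr_y[t_1,\dots,t_n]$.
\end{enumerate}
\end{say}

\section{Taylor expansions}

\begin{defn}\label{taylor.defn}
Let $R,\varpi$ be as in (\ref{tower.defn}) and $\fp\subset R$ a prime. Set
$u_0:=\varpi$ if $\varpi\in\fp$ and $u_0:=0$ otherwise. A {\it Taylor expansion}
at $\fp$ consists of $h\in R\setminus\fp$, of $u_1,\dots,u_n\in\fp$ and of a ring
homomorphism
$$
\tau:R_h\to R_h[[\xi_1,\dots,\xi_n]],\qquad
\tau(f)=\textstyle{\sum_\alpha}\partial^\alpha(f)\xi^\alpha,
$$
with the following properties.
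\begin{enumerate}
\item The nonzero members of $u_0,\dots,u_n$ form a regular sequence in $R_h$
that generates $\fp R_h$.
\item $\tau(u_j)=u_j+\xi_j$ for $j\geq1$, and $\tau(\varpi)=\varpi$.
\item $\partial^0$ is the identity and
$\partial^\alpha\partial^\beta=\binom{\alpha+\beta}{\alpha}\partial^{\alpha+\beta}$.
\item $h^{|\alpha|}\partial^\alpha(R)\subset R$ for every $\alpha$.
\end{enumerate}
We may replace $h$ by any multiple that is not in $\fp$; we call this
{\it enlarging} $h$. We write $(u)$ for the ideal $(u_1,\dots,u_n)$.
\end{defn}

\begin{prop}\label{taylor.prop}
Let $R$ be a regular, $F$-finite domain, or as in (\ref{princ.thm}.2). Set
$\varpi:=p$ if $\Lambda$ is a Cohen ring and $\varpi:=1$ otherwise. Then $R$ has
a Taylor expansion at every prime.
\end{prop}

Proof. Call $z_1,\dots,z_l$ {\it coordinates} on a ring $B$ if we are given a
homomorphism $\tau_z:B\to B[[\xi]]$ that satisfies (\ref{taylor.defn}.3) and
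sends $z$ to $z+\xi$.

Let $v_1,\dots,v_l\in B$ have Jacobian matrix $H$ and set $\Delta:=\det H$. Over
$B_\Delta$ we can use $\zeta:=\tau_z(v)-v$ as variables instead of $\xi$. This
makes the $v_i$ coordinates on $B_\Delta$. Indeed, (\ref{taylor.defn}.3) says that
we have an action of the formal additive group. The new map moves a point within
its orbit so that $v$ increases by $\zeta$, and this is again an action. If we
put $\xi=\Delta\xi'$ and $\zeta=\Delta^2\zeta'$ then
$$
\operatorname{adj}(H)\cdot\zeta'=\xi'+(\mbox{higher terms with coefficients in } B).
$$
So $\xi'$ is a power series in $\zeta'$ over $B$, and
$$
\Delta^{2|\alpha|}\partial_v^\alpha(B)\subset B.
\eqno{(\ref{taylor.prop}.1)}
$$
Choose $u_j$ as in (\ref{taylor.defn}.1). It is enough to find coordinates on
some $R_h$ that start with $u_1,\dots,u_n$, fix $\varpi$ and satisfy
(\ref{taylor.defn}.4).

Assume that $R$ is $F$-finite. The $u_j$ and lifts of a $p$-basis of the residue
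field form a $p$-basis of $R_\fp$, as one sees after completion. Hence they form
a $p$-basis of some $R_h$, and we may choose them in $R$. A $p$-basis gives
coordinates in a unique way, since $\tau_z$ must fix the $p^e$th powers modulo
the $\xi_i^{p^e}$. Now cover $\spec R$ by finitely many affine open sets that
have a $p$-basis. On each of them $\Delta$ divides a power of $h$, so
(\ref{taylor.defn}.4) follows from (\ref{taylor.prop}.1) after enlarging $h$.

In case (\ref{princ.thm}.2), let $k$ be the residue field of $\Lambda$. The
$x_i$ and $y_i$ are coordinates on $R$. If $k$ has characteristic $p$, we may add
finitely many members $b_i\in\Lambda$ of a lifted $p$-basis of $k$, because
$\Lambda$ is $p$-adically formally \'etale over the polynomial ring on such a
basis. By (\ref{taylor.prop}.1) it remains to show that, for some such choice,
the Jacobian matrix of $\fp$ has rank $n$ modulo $\fp$.

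Assume first that there are no variables $y_i$. If $R/\fp$ has characteristic 0
then it is finite and generically \'etale over a power series ring over
$\Lambda$, which gives the rank. Otherwise we work in $k[[x]]$ and use Nagata's
criterion \cite[Thm.30.10]{Mat86}: the Jacobian matrix of a prime with respect to
all derivations has rank equal to its height. Modulo any power of the maximal
ideal, a derivation acts on the $u_j$ as a finite combination of the
$\partial/\partial x_i$ and $\partial/\partial b_i$. Since submodules are closed,
these derivations are enough.

In general, homogenize $\fp$ with a new variable $y_0$. The extension to
$\Lambda[[x,y_0,\dots,y_b]]$ is a prime of the same height. Apply the previous
case, remove $\partial/\partial y_0$ by Euler's formula and set $y_0=1$. \qed

\begin{say}[Constants]\label{const.say}
Given a Taylor expansion, let
$$
\rho(f):=\textstyle{\sum_\alpha}(-u)^\alpha\partial^\alpha(f),
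$$
an element of the $(u)$-adic completion of $R_h$. Then $\rho$ is a ring
homomorphism, $\rho(u_j)=0$ for $j\geq1$, $\rho(\varpi)=\varpi$ and
$\rho(f)\equiv f \bmod (u)$. Using (\ref{taylor.defn}.3) and the binomial formula
we get that
$$
\partial^\beta\rho(f)=0\ \mbox{ for }\beta\neq0,
\qtq{and}
f=\textstyle{\sum_\alpha}\rho(\partial^\alpha f)\,u^\alpha.
\eqno{(\ref{const.say}.1)}
$$
Let $\rho_Q(f)\in R_h$ be the sum of the terms with $|\alpha|<Q$. Since
$\partial^\beta$ maps $(u)^Q$ into $(u)^{Q-|\beta|}$, we see that
$$
\partial^\beta\rho_Q(f)\in(u)^{Q-|\beta|}R_h\qtq{for} 0<|\beta|<Q.
\eqno{(\ref{const.say}.2)}
$$
Finally, $\tau(h)\in h\cdot R[[\xi/h^2]]$ by (\ref{taylor.defn}.4), hence
$$
\partial^\alpha(h^kR)\subset h^{k-2|\alpha|}R.
\eqno{(\ref{const.say}.3)}
$$
\end{say}

\section{Principalization}

By (\ref{taylor.prop}), Theorem~\ref{princ.thm} is a special case of the
following.

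\begin{thm}\label{main.thm}
Let $R,\varpi$ be as in (\ref{tower.defn}). Assume that $R$ has a Taylor
expansion at every prime, and an infinite subset whose pairwise differences are
units. Let $W\subsetneq X=\spec R$ be closed and let $\fa_i$ be finitely many
ideals such that $V(\fa_i)\subset W$. Then there is a tower over $W$ on which all
the $\fa_i$ are monomial.
\end{thm}

The proof takes up this section. We start with the division process, which is
purely formal.

\begin{defn}[Closed lists]\label{list.defn}
We work with polynomials in $u_1,\dots,u_n$ over
$\ZZ[a_1,a_2,\dots,\eta_1,\dots,\eta_n]$. A polynomial has {\it level} $j$ if
$u_j$ is the last variable that appears in it. Its {\it rank} is
$(j,\deg_{u_j})$. {\it Constants} are the polynomials that do not involve the
$u_j$; they have rank $(0,0)$. Ranks are ordered lexicographically.

An {\it entry} is a nonzero polynomial, together with an {\it exponent} $N\geq1$
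and a {\it type,} which is either {\it pure} or {\it mixed.} Pure entries are not
allowed to involve the $\eta_j$. A polynomial may appear in several entries.

A finite set of entries is a {\it closed list} if, for every entry $g$ of level
$j\geq1$ and exponent $N$, the following are also entries, unless they are 0.
\begin{enumerate}
\item The coefficients of $g$ as a polynomial in $u_j$, and $g$ minus its
leading term. These have exponent $N$ and the same type as $g$.
\item The coefficients of $g$ as a polynomial in $u_j-\eta_j$. These have
exponent $N$ and are mixed.
\item For every entry $\phi$ of level $j$ whose rank is at most that of $g$, the
coefficients $g_i$ of some expansion
$$
\ell^e g=\textstyle{\sum_i}g_i\phi^i,\qquad \deg_{u_j}g_i<\deg_{u_j}\phi,
$$
where $\ell$ is the leading coefficient of $\phi$. If $\phi$ has exponent $N_1$,
these have exponent $N^2+N_1^2+N+eN_1$. They are pure iff both $g$ and $\phi$ are.
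\end{enumerate}
\end{defn}

\begin{lem}\label{list.lem}
Every finite set of entries is contained in a closed list.
\end{lem}

Proof. Take the largest rank that occurs and has not been treated. Add the
entries (1--2) for all $g$ of this rank, and the entries (3) for all $\phi$ of
this rank. The new entries have smaller rank. Since the ranks are well ordered,
this stops. \qed

\begin{say}[The choices]\label{choice.say}
We prove (\ref{main.thm}) by noetherian induction on $W$, the case $W=\emptyset$
being clear. Let $\fp$ be a generic point of $W$ and choose a Taylor expansion at
$\fp$. After enlarging $h$ we may assume that, for some $N_0$ and every $i$,
$$
h\fp\subset(u_0,\dots,u_n)\qtq{and} h\fp^{N_0}\subset\fa_i.
\eqno{(\ref{choice.say}.1)}
$$
If $\varpi\notin\fp$, we also assume that $\varpi$ divides $h$.

Let $f_1,\dots,f_l$ consist of generators of each of the $\fa_i$. Take the
polynomials with indeterminate coefficients
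$$
F_k:=\textstyle{\sum_{|\alpha|\leq N_0+1}}a_{k\alpha}u^\alpha
\qquad(1\leq k\leq l)
$$
as pure entries of exponent $N_0+2$, and fix a closed list that contains them.
Let $K$ be the largest exponent in it and set $Q:=K^2+1$.

Only now do we give values to the indeterminates. Set $d:=h^{2(Q+N_0+1)}$ and
$$
a_{k\alpha}:=\rho_Q\bigl(\partial^\alpha(d\cdot f_k)\bigr).
$$
These are in $R$ by (\ref{const.say}.3). From now on $d$ and the $a_{k\alpha}$
stay fixed, even if we enlarge $h$.

A pure constant entry $f$ is a polynomial in the $a_{k\alpha}$, hence
$f\equiv\rho(f)\bmod(u)^Q$. The ring $R_\fp/(u)$ is either a field or a DVR with
parameter $u_0$. So the image of $f$ in it is 0 or a unit times $u_0^i$, where
$i=0$ if $u_0=0$. Apply $\rho$ to this relation. After enlarging $h$ we get that
$f\equiv u_0^if'\bmod(u)^QR_h$, where $f'$ is either 0 or a unit of $R_h$.

Using also (\ref{const.say}.1--2), we can choose $m\geq2$ such that the following
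hold.
\begin{enumerate}\setcounter{enumi}{1}
\item $h^m(f_k-F_k/d)\in(u)^{N_0+2}R$ for every $k$.
\item $h^m(f-u_0^if')\in(u)^QR$ for every pure constant entry $f$.
\item $h^m\partial^\beta(a_{k\alpha})\in(u)^{Q-|\beta|}R$ for $0<|\beta|<Q$.
\item $d$ and every nonzero $f'$ is a quotient of 2 divisors of $h^m$ in $R$.
\end{enumerate}
Fix $C>2mK+Q$ and set
$$
\fb:=\fp+(h),\qquad J:=(u_0,\dots,u_n)+\fp^2,\qquad L:=J+\fb^C.
$$
Let $A:=R[t_1,\dots,t_n]$ and $\eta_j:=u_j-h^Ct_j$. Every entry $f$ now has a
value in $A$, also denoted by $f$. Let $f^\circ\in R$ be its value at $t=0$. If
$f$ has exponent $N$, its {\it precision} is
$$
M_f:=J^N\ \mbox{ if $f$ is pure},\qquad
M_f:=(J+\fb^{CN})^N\ \mbox{ if $f$ is mixed}.
$$
Our aim is to make the ideals $\mu_f:=(f)+M_f$ monomial, on a tower over
$W\times\Aff^n$. Once $\mu_f$ and $M_f$ are monomial, at any point either
$f\in M_f$, or $f$ is sharp and $(f)=\mu_f\supsetneq M_f$. We call $f$
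{\it negligible} in the first case and {\it exact} in the second. Both properties
persist under further permissible blow-ups.
\end{say}

\begin{say}[Using the induction]\label{induct.say}
The following ideals of $R$ have their zero sets in $W\cap V(h)\subsetneq W$.
\begin{enumerate}
\item $\fb$, $\fp+\fb^m$, $J+\fb^{2m}$ and the $\fa_i+(h^{2mK})$. Also
$(f^\circ)+J^N+\fb^{2mK}$ for every entry $f$ of exponent $N$, and $(v)+\fb^m$
for the divisors $v$ used in (\ref{choice.say}.5).
\item $(u_0,\dots,u_n)+\fb^C$.
\item $(f^\circ)+\fb^{CK^2}$ for every constant entry $f$.
\end{enumerate}
By induction they are monomial on a tower $Z\to X$ over $W\cap V(h)$. We apply
(\ref{twist.say}) with $\fd:=(h)$ and
$$
\Psi(f):=\textstyle{\sum_\alpha}\partial^\alpha(f)\,(-h^Ct)^\alpha .
$$
Note that $\Psi(u_j)=\eta_j$, and $\Psi$ is the identity modulo $h^{C-1}$ by
(\ref{taylor.defn}.4). The ideals in (1) contain $h^{C-1}$, so they are preserved
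by $\Psi$. So is (2). Hence the ideals in (1--2) are monomial on $Z_0:=Z^\Psi$.

At a point of $Z_0$, the principal ideal $\fp+\fb^m$ equals $\fp$ or $\fb^m$. We
call the point {\it outer} if $\fb^m\subset\fp$ and {\it inner} otherwise. Points
of later blow-ups are named after their images in $Z_0$.

At an outer point $J\supset\fb^{2m}$. Using (\ref{choice.say}.1) and
$f\equiv f^\circ\bmod h^C$, we get that
$$
J=L=J+\fb^{2m},\quad \fa_i=\fa_i+(h^{2mK}),\quad
\mu_f=(f^\circ)+J^N+\fb^{2mK}.
\eqno{(\ref{induct.say}.4)}
$$
Thus all these ideals are already monomial at the outer points.

At an inner point $\fp\subsetneq\fb^m$. So the principal ideal $\fb$ equals
$(h)$, and (\ref{choice.say}.1) gives that
$$
J=(u_0,\dots,u_n)\subset L\subset(h^m).
\eqno{(\ref{induct.say}.5)}
$$
In particular, $L$ is the ideal (2). So $L$ is monomial everywhere on $Z_0$.
Furthermore, $(v)=(v)+\fb^m$ at an inner point. So $d$ and the nonzero $f'$ are
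sharp there, and each of them generates a monomial ideal that is defined on all
of $Z_0$.

\medskip
{\it Claim \ref{induct.say}.6.} If $f$ is a constant entry then
$f\equiv\Psi(f^\circ)\bmod L^{K^2}$ at every inner point.
\medskip

Proof. Since $\Psi(u_j)=\eta_j$, it is enough to show that
$\Psi(a)-a\in L^{Q-1}$ for $a=a_{k\alpha}$. Consider the terms
$\partial^\beta(a)(-h^Ct)^\beta$. If $0<|\beta|<Q$, the term is in
$h^{-m}L^Q\subset L^{Q-1}$ by (\ref{choice.say}.4) and (\ref{induct.say}.5). If
$|\beta|\geq Q$, it is divisible by $h^{(C-1)Q}$, hence by $h^{C(Q-1)}$. \qed
\end{say}

\begin{say}[Making $J$ monomial]\label{J.say}
On $Z_0$ write $J=L\cdot\fc$. Let $z_0\in V(\fc)$. Then $z_0$ is inner and
$L\neq J$. Therefore $L=(h^C)$ and
$$
\fc=(G_1,\dots,G_n)+u_0L^{-1}\qtq{where} G_j:=u_j/h^C=t_j+\eta_j/h^C.
$$
We claim that the $G_j$ are transversal. If $h$ is a unit at $z_0$, then the
boundary is at most $(\varpi=0)$ and this follows from (\ref{taylor.defn}.1).
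Otherwise let $y\in Z$ be the image of $z_0$. Since $\Psi(u_j)=\eta_j\in(h^C)$,
(\ref{twist.say}.1) shows that $u_j/h^C\in\OO_y$, and that it maps to
$\eta_j/h^C$ modulo $h$. Since $h\in(s_1,\dots,s_r)$, the $G_j$ are translates of
the $t_j$ in a localization of
$\bigl(\OO_y/(s_1,\dots,s_r)\bigr)[t_1,\dots,t_n]$. So they are transversal.

Apply (\ref{transv.lem}) to $\fc$. This makes $J$ monomial. Then use
(\ref{compare.lem}) to make $J$ and the $\fb^i$ comparable for $i\leq CK^2$. Now
all the $M_f$ are monomial.

Let $z$ be a weighted inner point of the resulting model, with image
$z_0\in Z_0$. We define a ring $B$ and {\it initial keys} $\phi_j$, each lying in
a monomial ideal $\mu_{\phi_j}$. There are 2 cases.

\medskip
{\it Case I: $z_0\notin V(\fc)$.} Then $\fb^C\subset J=L$, so $h$ vanishes at
$z_0$. Set $\phi_j:=u_j-\eta_j=h^Ct_j$, $\mu_{\phi_j}:=\fb^C$ and $B:=\gr_y$.

\medskip
{\it Case II: $z_0\in V(\fc)$.} Set $\phi_j:=u_j$, $\mu_{\phi_j}:=J$ and
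$B:=\gr_{z_0}/(G_1,\dots,G_n)$.

\medskip
In both cases
$$
\gr_z\mbox{ is a localization of the polynomial ring } B[T_1,\dots,T_n],
\quad T_j=\lf_{\mu_{\phi_j}}(\phi_j).
\eqno{(\ref{J.say}.1)}
$$
This follows from (\ref{twist.say}.3) in Case I and from (\ref{transv.lem}) in
Case II. We have only multiplied the variables by $\lf(h)^C$, which comes from a
unit of $B$. (In Case I use that $\Psi(h)\equiv h\bmod h^2$.)
\end{say}

\begin{say}[The constant entries]\label{constant.entry.say}
We claim that, after using (\ref{compare.lem}) once more, $\mu_f$ is monomial for
every constant entry $f$. Moreover, if $f$ is exact at an inner point, then
$\lf(f)$ comes from $B$.

By (\ref{induct.say}.4) we need to look at inner points only. Assume first that
$f$ is mixed or that we are in Case I. Then
$M_f\supset L^{K^2}\supset\fb^{CK^2}$, and (\ref{induct.say}.6) gives that
$$
\mu_f=\Psi\bigl((f^\circ)+\fb^{CK^2}\bigr)+M_f.
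$$
Both summands are monomial, the first by (\ref{twist.say}.2). If $f$ is exact
then $h$ vanishes at $z_0$, $f^\circ$ is sharp at $y$ and $\lf(f)$ is the image
of $\lf(f^\circ)\in\gr_y$. In both cases $\gr_y$ maps to $B$.

If $f$ is pure and we are in Case II, then (\ref{choice.say}.3) and
(\ref{induct.say}.5) show that $f\equiv u_0^if'$ modulo $J^{Q-1}\subset M_f$. Here
$u_0^if'$ is either 0 or sharp at $z_0$. Again $\mu_f$ is a sum of monomial
ideals, and if $f$ is exact then $\lf(f)$ comes from $\gr_{z_0}$.

Only finitely many monomial ideals appear in these sums, so we can make them
comparable.
\end{say}

\begin{say}[The other entries]\label{euclid.say}
We treat the remaining entries one at a time, in order of increasing rank. While
we work on level $j$, we maintain the following. The ideal $\mu_f$ is monomial
for every entry $f$ treated so far. At every weighted inner point $z$ of the
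current model there are a ring $B$ and a {\it key} $\phi$ such that
\begin{enumerate}
\item $\gr_z$ is a localization of the polynomial ring
$B[T,T_{j+1},\dots,T_n]$, where $T=\lf_{\mu_\phi}(\phi)$.
\item If $f$ has been treated and is exact at $z$, then $\lf(f)$ comes from
$B[T]$. If $f$ has smaller rank than $\phi$, then $\lf(f)$ comes from $B$.
\item Either $\phi=\phi_j$, or $\phi$ is a treated entry of level $j$. In the
second case its leading coefficient, viewed as an entry by (\ref{list.defn}.1),
is exact at $z$. If, in addition, $\phi$ is mixed of exponent $N_1$, then
$\fb^{CN_1^2}\subset J$ at $z$.
\end{enumerate}
We may always invert those elements of $B$ that become units in $\gr_z$.

At the start these hold by (\ref{J.say}--\ref{constant.entry.say}). When level $j$
is finished, we replace $B$ by $B[T]$ and $\phi$ by $\phi_{j+1}$. The blow-ups of
(\ref{compare.lem}) preserve (1--3).

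Let $g$ be the next entry, with level $j$ and exponent $N$. For every possible
key $\phi$, (\ref{list.defn}.1--3) give an expansion
$$
\ell^eg=\textstyle{\sum_i}g_i\phi^i,
\eqno{(\ref{euclid.say}.4)}
$$
where $\ell=1$ and $\mu_\ell:=(1)$ if $\phi$ is an initial key. The nonzero $g_i$
are entries of smaller rank than $\phi$, so they have been treated. We make $M_g$
and all the monomial ideals
$$
\nu_i:=\mu_{g_i}\cdot\mu_\phi^{\,i}\cdot\mu_\ell^{-e}
$$
comparable, for all the finitely many possible keys.

\medskip
{\it Claim \ref{euclid.say}.5.} At an inner point $z$ one of the following holds.
\begin{enumerate}
\item[(a)] $\mu_g$ is monomial at $z$, and if $g$ is exact then $\lf(g)$ comes
from $B[T]$.
\item[(b)] $g=vG$, where $v$ is sharp, $(v)\supsetneq M_g$ and $G$ is transversal.
Furthermore, $\lf_{(v)}(g)$ is the image of a polynomial $P\in B[T]$, and $g$ has
the properties required of a key in (3).
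\end{enumerate}
\medskip

Proof. If the leading coefficient of $g$ is negligible, then $g$ is congruent
modulo $M_g$ to $g$ minus its leading term. If $g$ is mixed and
$J\subset\fb^{CN^2}$, then $u_j\in M_g$, so $g$ is congruent modulo $M_g$ to
$g|_{u_j=0}$. In both cases $g$ is congruent to 0 or to a treated entry with the
same precision, hence (a) holds. We may thus assume that $g$ has the properties
required in (3).

Let $\phi$ be the key at $z$. We check that
$$
M_{g_i}\subset\ell^eM_g\qtq{at $z$, for every $i$.}
\eqno{(\ref{euclid.say}.6)}
$$
If $\phi$ is the initial key $u_j$ then $M_{g_i}=M_g$. If $\phi$ is the initial
key $u_j-\eta_j$ then we are in Case I, so $\fb^C\subset J$ and
$M_{g_i}=J^N=M_g$. Finally let $\phi$ be an entry of exponent $N_1$, and let $N'$
be the exponent of the $g_i$. If $g$ or $\phi$ is mixed, then $\fb^{CN'}\subset J$
by (3), since $N'\geq N^2+N_1^2$. So $M_{g_i}=J^{N'}$, whatever the types. Since
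$\ell$ is exact, $(\ell)\supset J^{N_1}$. Also $M_g\supset J^N$ and
$N'\geq N+eN_1$. This proves (\ref{euclid.say}.6).

We can therefore drop the negligible coefficients and get that
$$
g\equiv\ell^{-e}\textstyle{\sum_{g_i\ \mathrm{exact}}}\ g_i\phi^i \mod M_g.
$$
The $i$th term lies in $\nu_i$. If all the $\nu_i$ in this sum are contained in
$M_g$, then $g$ is negligible and (a) holds. Otherwise let $\nu=(v)$ be the
largest of them. Then $\nu\supsetneq M_g$ and $G:=g/v\in\OO_z$. By (2),
$\lf_\nu(g)$ is the image of
$$
P:=\lf(\ell)^{-e}\textstyle{\sum_{\nu_i=\nu}}\ \lf(g_i)\,T^i\in B[T].
$$
The coefficients in this sum are units of $B$. A polynomial with a unit
coefficient is a non-zerodivisor. By (1), it follows that $\lf_\nu(g)=\lf(v)G$ is
a non-zerodivisor on $\gr_z$. So either $G$ is a unit and (a) holds, or $G$ is
transversal and (b) holds. \qed

\medskip
Together with (\ref{induct.say}.4), this shows that near every point
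$\mu_g=\nu\cdot\fc$, where $\nu$ is monomial and $\fc$ is either $(1)$ or
$(G)+\nu^{-1}M_g$ with $G$ transversal. Such a $\fc$ is the unit ideal at the
generic points of the boundary divisors. So $\nu$ is unique, and the local
decompositions glue. Apply (\ref{transv.lem}) to $\fc$ and $M:=\nu^{-1}M_g$. This
makes $\mu_g$ monomial. The centers lie over $V(M_g)\subset W\times\Aff^n$.

It remains to check (1--3) on the new model. Over points of type (a) nothing has
changed and we keep $B$ and $\phi$. Let $z'$ lie over a point $z$ of type (b).
Then $\gr_z/(G)$ is a localization of $B'[T_{j+1},\dots,T_n]$, where
$B':=B[T]/(P)$. By (\ref{transv.lem}), $\gr_{z'}$ is a localization of a
polynomial ring in 1 variable over $\gr_z/(G)$. After multiplying by the unit
$\lf(v)$, this variable is $T':=\lf_{\mu_g}(g)$. Thus $\gr_{z'}$ is a
localization of
$$
B'[T',T_{j+1},\dots,T_n].
$$
The leading forms of the earlier exact entries come from $B'$, and if $g$ is
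exact then $\lf(g)=T'$. So (1--3) hold with the ring $B'$ and the key $g$.
\end{say}

\begin{say}[End of the proof of Theorem~\ref{main.thm}]
We now have a tower over $W\times\Aff^n$ on which every $\mu_f$ is monomial. At
an inner point, (\ref{choice.say}.1--2) and (\ref{induct.say}.5) give that
$$
J^{N_0+1}\subset\fa_i,\qquad f_k\equiv F_k/d \bmod J^{N_0+1}
\qtq{and} d^{-1}J^{N_0+2}\subset J^{N_0+1}.
$$
For the last one note that $d\in R$ is a quotient of divisors of $h^m$, so it
divides $h^m$. Therefore
$$
\fa_i=J^{N_0+1}+\textstyle{\sum_k}\,d^{-1}\mu_{F_k},
$$
where we sum over the generators of $\fa_i$. Making these monomial ideals
comparable, we achieve that the $\fa_i$ are monomial at the inner points. They
are monomial at the outer points by (\ref{induct.say}.4). Finally
(\ref{fiber.lem}) gives a tower over $W$ on which the $\fa_i$ are monomial. \qed
\end{say}

\section{Complete intersection models}

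Another twist turns principalization into an embedded form of
Theorem~\ref{lci.thm}.

\begin{prop}\label{embed.prop}
Let $R$ be as in (\ref{main.thm}), $\fq\subset R$ a prime of height $c\geq1$ and
$Y:=V(\fq)$. Let $W\subsetneq Y$ be a closed subset such that $Y\setminus W$ is
regular and disjoint from $(\varpi=0)$. Let $\fa\subset R$ be an ideal such that
$V(\fa)\subset W$.

Then there is a tower over $W$ on which $\fa$ is monomial and the strict
transform of $Y$ is locally defined by $c$ transversal equations.
\end{prop}

Proof. A Taylor expansion at a point of $Y\setminus W$ gives a homomorphism
$f\mapsto\sum h^{|\alpha|}\partial^\alpha(f)\xi^\alpha$ from $R$ to $R[[\xi]]$.
Its linear part consists of derivations for which the Jacobian matrix of $\fq$ has
rank $c$ at that point, hence nearby. Composing finitely many of these, we get a
homomorphism
$$
\sigma:R\to R[[\xi_1,\dots,\xi_n]],\qquad
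\sigma(f)=f+\textstyle{\sum_j}D_j(f)\xi_j+\cdots,
$$
that fixes $\varpi$, such that the rank is $c$ everywhere on $Y\setminus W$.

Fix generators of $\fq$. Let $F$ run through their subsets with $c$ elements,
viewed as column vectors. For each $F$, let $H$ run through the $c\times c$
submatrices of $(D_jF)$, and let $g$ run through generators of $(F):\fq$. Write
$\Delta:=\det H$. At a point of $Y\setminus W$ where $\Delta\neq0$, the set $F$
generates $\fq$. Thus, if $\fb\subset R$ is the ideal of $W$, there is a $k$ such
that
$$
\fb^k\subset\fq+\textstyle{\sum}(g\Delta)\qtq{and}\fb^k\subset\fa.
\eqno{(\ref{embed.prop}.1)}
$$
Fix $C>k+1$. By (\ref{main.thm}) and (\ref{compare.lem}) there is a tower
$Z\to X$ over $W$ on which the ideals
$$
\fa,\quad \fb,\quad \fq+\fb^C,\quad (g\Delta)+\fb^C,\quad
\fb^C\cdot\bigl((\Delta)+\fb^C\bigr),\quad
(\operatorname{adj}(H)\cdot F)+\fb^{2C}
$$
are all monomial and comparable.

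Let $b_i$ be generators of $\fb^C$ and $\hat A$ the $\fb$-adic completion of
$R[t_{ij}]$. Substituting $\xi_j=\sum_ib_it_{ij}$ into $\sigma$ gives an
automorphism $\Phi$ of $\hat A$, as in (\ref{twist.say}). It is the identity
modulo $\fb^C$. Let $\tilde Y\subset Z\times_X\spec\hat A$ be defined by the
saturation of $\Phi(\fq)$ with respect to $\fb$.

\medskip
{\it Claim \ref{embed.prop}.2.} At every point over $W$, the scheme $\tilde Y$ is
defined by $c$ transversal equations.
\medskip

Proof. Take a point of $\tilde Y$ over $W$, with image $y\in Z$. Write $\fb=(b)$
at $y$. Then $\xi_j=b^C\xi'_j$, where the $\xi'_j$ are part of a linear
coordinate system of $\OO_y[t_{ij}]$. Note that, at our point, $\Phi(\fq)$
contains no divisor of a power of $b$.

It follows that $\fq\subset(b^C)$ at $y$. Indeed, otherwise some $f\in\fq$
properly divides $b^C$, and then so does $\Phi(f)$. By (\ref{embed.prop}.1), some
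$g\Delta$ therefore divides $b^k$. Keeping $F$ and $g$, we change $H$ so that
$\Delta$ divides all the other maximal minors of $(D_jF)$. We may assume that $H$
is formed by the first $c$ columns.

Since $\Phi(g)$ and $\Delta$ divide $b^k$, the ideals $\Phi(\fq)$ and
$\bigl(\operatorname{adj}(H)\cdot\Phi(F)\bigr)$ have the same saturation. By
Cramer's rule, the second one is generated by elements of the form
$$
e_i+b^C\Delta\bigl(\xi'_i+\textstyle{\sum_{j>c}}\gamma_{ij}\xi'_j\bigr)
+b^{2C}(\cdots)\qquad(1\leq i\leq c),
$$
where the $e_i$ are the components of $\operatorname{adj}(H)\cdot F$ and
$\gamma_{ij}\in\OO_y$. Every $e_i$ is divisible by $b^C\Delta$. Otherwise, by
comparability, one of them would properly divide $b^C\Delta$, and so would the
corresponding generator. Dividing by $b^C\Delta$ we get functions
$$
G_i\equiv\xi'_i+\textstyle{\sum_{j>c}}\gamma_{ij}\xi'_j+\gamma_i \mod b,
\qtq{where}\gamma_i\in\OO_y.
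$$
These are transversal. In particular, the ideal $(G_1,\dots,G_c)$ is saturated,
so it defines $\tilde Y$. \qed

\medskip
Now twist $Z$ by $\Psi:=\Phi^{-1}$. Over $W$, the strict transform of
$Y\times\Aff$ in $Z^\Psi$ corresponds to $\tilde Y$, where $\Aff$ is the affine
space with coordinates $t_{ij}$. Away from $W$ it is regular and disjoint from
the boundary. So it is everywhere defined by $c$ transversal equations. The ideal
$\fa$ is preserved by $\Psi$, hence it is monomial on $Z^\Psi$.

Apply (\ref{fiber.lem}), treating this strict transform as one more center. We
get a tower over $W$ and a subscheme $Y'$ on it that is locally defined by $c$
transversal equations. It agrees with $Y$ over $X\setminus W$. It has no
associated points over $W$, since $\fb$ is monomial. So $Y'$ is the strict
transform of $Y$. \qed

\begin{say}[Proof of Theorem~\ref{lci.thm}]
First we write $S=R/\fq$, where $R$ is as in (\ref{main.thm}).

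Every $F$-finite ring is a quotient of a regular, $F$-finite ring
\cite[Rem.13.6]{Gab04}. In case (\ref{lci.thm}.1) let $R$ be the completion of
such a ring along the kernel. It is a regular, $F$-finite domain and $\fq$ lies
in its Jacobson radical. So lifts of the elements of an infinite subfield of $S$
have unit differences.

In case (\ref{lci.thm}.2), Cohen's structure theorem gives an $R$ as in
(\ref{princ.thm}.2). We take $\Lambda=k$ if $S$ and $k$ have the same
characteristic. In both cases $R$ has Taylor expansions by (\ref{taylor.prop}).

If $\fq=0$, use (\ref{main.thm}). Otherwise apply (\ref{embed.prop}) to the
preimage of $\fa$. The strict transform $Y'$ is regularly embedded in an lci
scheme, so it is lci, and $\fa\OO_{Y'}$ is invertible. The morphism $Y'\to Y$ is
a composite of blow-ups whose centers lie over $W$. It is therefore the blow-up
of a single ideal $I$ with $V(I)\subset W$; see \cite[Tag 080B]{stacks}. \qed
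\end{say}

The automorphisms $\Psi$ and $\Phi$ need global vector fields, and
(\ref{fiber.lem}) needs infinitely many constants. I do not know how to avoid
either.

\begin{question}\label{last.ques}
Does Theorem~\ref{princ.thm} hold for every excellent, regular scheme? Does every
quasi-excellent, integral scheme have an lci blow-up that is an isomorphism over
the regular locus?
\end{question}

\end{document}
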